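\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\hE}{\widehat{\mathcal E}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\Mat}{\mathrm M}
\newcommand{\sA}{\mathsf A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathop{\mathrm{Ad}}\nolimits}
\newcommand{\nn}[1]{\Vert #1\Vert}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\ep}{\varepsilon}

\title{Edge algebras and the classification of gapped frustration free Hamiltonians on quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

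\begin{document}
\maketitle

\begin{abstract}
We classify the bulk phases of all translation invariant, finite range, frustration free Hamiltonians on quantum spin chains which are gapped on intervals. No bound on the ground state degeneracy is assumed. The ground states on a half-infinite chain form the state space of a $C^*$-algebra, and this algebra with its shift, up to an equivalence modelled on symbolic dynamics, is a complete invariant. After blocking, a phase contains a commuting Hamiltonian if and only if the algebra is AF, and such phases are classified by dimension groups. We also give a nearest neighbor spin one chain whose phase contains no commuting Hamiltonian, even after stacking.
\end{abstract}

\section{Introduction}

A deformation of a Hamiltonian which keeps the gap open transports the ground states by a quasi-local automorphism \cite{BMNS,NSY}. The classification problem of gapped phases asks when such an automorphism exists. On spin chains it was first studied for the parent Hamiltonians of matrix product states \cite{FNW,CGW,SPC,BO}. The models of Bachmann and Nachtergaele \cite{BN} brought the edge ground states into the problem. Ogata introduced a class of Hamiltonians with asymmetric edges, characterized it, and classified its non-degenerate part by the two edge degeneracies \cite{O1,O2,O3}. She deduced that the gapped frustration free Hamiltonians with bounded degeneracy and a unique bulk ground state form one bulk phase. Invertible states were classified in \cite{KSY}.

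The matrix product approach requires the number of ground states on an interval to stay bounded, and a gap does not force this. Chains with kinks, chains with classical constraints, and Temperley--Lieb chains \cite{FN} can be gapped while the degeneracy grows, even exponentially. Then no finite dimensional auxiliary system describes the ground state structure. Beigi \cite{Be} classified commuting chains under a scale invariance assumption, but we know of no classification in general. Two questions arise. Do the edge states still determine the phase? Does every phase contain a commuting Hamiltonian, as the picture of renormalization fixed points with zero correlation length suggests?

The answer to the first question is yes, and one edge is enough. The matrix algebra describing the edge in \cite{O1} has to be replaced by a $C^*$-algebra, and one has to remember how translation acts on it. The answer to the second question is no, and the edge algebra tells exactly when it fails.

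Several ingredients have a history. Ground state projections in the bidual are studied in \cite{PPS}, and boundary algebras of topologically ordered models in \cite{JNPW}. Algebras of compressed observables occur for quantum groups and subproduct systems \cite{VV,HN}. Our equivalence relation is modelled on those of Williams and Krieger for subshifts of finite type \cite{Wi,Kr}. Our example is a spin one relative of the frustration free bosonic quantum breakdown model \cite{HHL}.

General notations are collected in Appendix \ref{sec:nota}.

\subsection{Hamiltonians and ground state phases}

Let $\cA=\bigotimes_{x\in\bZ}\Mat_d$, and let $\Phi$ be a positive, translation invariant, finite range interaction. For a finite interval $I$, set $H_I=\sum_{X\subset I}\Phi(X)$, and let $G_I$ be the projection onto $\ker H_I$.

\begin{defn}
We denote by $\cJ$ the class of all such Hamiltonians $H=(H_I)$, with arbitrary $d$, for which there is $\gamma>0$ with $G_I\ne0$ and $H_I\ge\gamma(1-G_I)$ for all $I$. We call $H$ \emph{commuting} if the $\Phi(X)$ commute.
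\end{defn}

For an infinite interval $\Gamma$, we set $G_\Gamma=\inf_{I\subset\Gamma}G_I\in\cA_\Gamma^{**}$. The set $\cS_\Gamma(H)$ of ground states consists of the states $\omega$ on $\cA_\Gamma$ with $\omega(G_\Gamma)=1$. Equivalently, these are the weak-$*$ limits of finite volume ground states.

The class $\cJ$ is closed under \emph{stacking} two chains, and under \emph{blocking} $k$ sites into one. It is also closed under \emph{adding ancillas}. By this we mean embedding $\bC^d\subset\bC^D$, extending each $\Phi(X)$ by zero, and adding the on-site projection onto the complement of $\bC^d$. This does not change the ranges of the $G_I$.

A \emph{flow} is the time one automorphism of a piecewise continuous time dependent interaction $\Psi(I,t)$, supported on intervals, with
\[
\sup_{t,\,|I|=n}\nn{\Psi(I,t)}=O(n^{-\infty}).
\]
It is \emph{exponential} if this decay is exponential. It is \emph{periodic} if $\Psi$ is invariant under some non-zero translation.

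\begin{defn}
We say that $H_0,H_1\in\cJ$ are \emph{in the same phase} if, after adding ancillas to reach a common $D$, there is a flow $\alpha$ with $\cS_\bZ(H_1)\circ\alpha=\cS_\bZ(H_0)$. Equivalently, $\alpha(G^0_\bZ)=G^1_\bZ$.
\end{defn}

\begin{rem}
A uniformly gapped $C^1$-path gives such a flow \cite{BMNS}. Conversely, given $\alpha$, transport $\Phi_0$ along the flow and then interpolate linearly to $\Phi_1$. This is a path of quasi-local frustration free interactions with a uniform bulk gap. We classify phases in this bulk sense. For the finer $C^1$-classification of \cite{O1}, which keeps the range, the unit cell and both boundaries, our invariant gives only a necessary condition.
\end{rem}

\subsection{Edge systems}

The \emph{edge algebra} of $H\in\cJ$ is the norm closure
\[
\cE=\overline{G_{\ge0}\,\cA_{\ge0}\,G_{\ge0}}\subset\cA_{\ge0}^{**}.
\]
We will see that it is a unital $C^*$-algebra with state space $\cS_{[0,\infty)}(H)$. It is a corner of $\overline{G_{\ge1}\cA_{\ge0}G_{\ge1}}\cong\Mat_d\otimes\cE$. We denote this inclusion by
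\[
\lambda:\cE\to\Mat_d\otimes\cE,
\]
and call $(\cE,\lambda)$ the \emph{edge system}. For the Hamiltonians in $\mathrm{ClassA}$ of \cite{O1}, $\cE$ is the matrix algebra $\Mat_{n_0(k_R+1)}$.

A \emph{morphism} from $\cE$ to $\cE'$ is a $*$-homomorphism $\theta:\cE\to\Mat_N\otimes\cE'$ for some $N$, not necessarily unital. Morphisms are composed by $\eta\theta:=(\id\otimes\eta)\circ\theta$. Blocking $k$ sites replaces $(\cE,\lambda)$ by $(\cE,\lambda^k)$.

We write $\theta\cong\theta'$ if some rectangular contraction $v$ over $\cE'$ satisfies
\[
v\theta(A)v^*=\theta'(A),\qquad v^*\theta'(A)v=\theta(A)\qquad(A\in\cE).
\]
If these identities hold in the limit along a sequence of contractions, $\theta$ and $\theta'$ are \emph{approximately equivalent}. \emph{Weak equivalence} is the equivalence relation generated by approximate equivalence and point-norm homotopy. It is preserved by composition on either side.

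\subsection{The main results}

\begin{thm}\label{thm:main}
Let $H_0,H_1\in\cJ$ have edge systems $(\cE_0,\lambda_0)$ and $(\cE_1,\lambda_1)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $H_0$ and $H_1$ are in the same phase.
\item[(ii)] They are in the same phase by a periodic exponential flow.
\item[(iii)] There are $\ell\ge1$ and morphisms $\phi_0$ from $\cE_0$ to $\cE_1$ and $\phi_1$ from $\cE_1$ to $\cE_0$ such that
\[
\phi_1\phi_0\cong\lambda_0^\ell,\qquad\phi_0\phi_1\cong\lambda_1^\ell.
\]
\item[(iv)] Condition (iii) holds with weak equivalence in place of $\cong$.
\end{enumerate}
\end{thm}

Conditions (iii) and (iv) refer only to abstract $C^*$-algebras and homomorphisms. No locality is required of $\phi_0$ and $\phi_1$.

Let $\sA$ be a square matrix of non-negative integers without zero rows or columns, and consider the graph with $\sA_{wv}$ edges from $v$ to $w$. The \emph{classical chain} $H_\sA$ has the edges as on-site basis. It gives energy one to each pair of neighboring edges which do not form a path. Recall that a $C^*$-algebra is AF if it is the closure of an increasing union of finite dimensional subalgebras.

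\begin{thm}\label{thm:af}
\begin{enumerate}
\item[(1)] For $H\in\cJ$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\cE$ is AF;
\item[(b)] some blocking of $H$ is in the phase of a classical chain;
\item[(c)] some blocking of $H$ is in the phase of a commuting Hamiltonian in $\cJ$.
\end{enumerate}
\item[(2)] Two Hamiltonians with AF edge algebras are in the same phase if and only if some order isomorphism $K_0(\cE_0)\to K_0(\cE_1)$ intertwines $\lambda_{0*}^\ell$ and $\lambda_{1*}^\ell$ for some $\ell\ge1$.
\end{enumerate}
\end{thm}

For $H_\sA$, the pair $(K_0(\cE),\lambda_*)$ is the dimension group of $\sA$ with its shift. By Krieger's theorem \cite{Kr}, two classical chains are therefore in the same phase if and only if the $\ell$-th powers of their matrices are shift equivalent over $\bZ_+$ for some $\ell$.

If the degeneracy is bounded, then $\cE$ is finite dimensional and $\lambda_*$ is a permutation. The only invariant left is the number of pure bulk ground states, as expected from \cite{SPC,O3}.

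\begin{thm}\label{thm:ex}
Let $d=3$, with basis $\ket0,\ket1,\ket2$. Let $H$ be the nearest neighbor Hamiltonian whose interaction is the projection onto the span of
\[
\sqrt2\,\ket{2,0}-\ket{0,1},\qquad\ket{2,1}-\sqrt2\,\ket{0,2}.
\]
Then $H\in\cJ$, and a quotient of its edge algebra contains a non-unitary isometry. For every $H'\in\cJ$, no blocking of the stack of $H$ and $H'$ is in the phase of a commuting Hamiltonian in $\cJ$.
\end{thm}

In Section \ref{sec:edge} we construct the edge system and reduce Theorem \ref{thm:main} to two propositions. The first is proven in Section \ref{sec:nec}. The second is proven in Section \ref{sec:suf}, using a rigidity result from Section \ref{sec:rig}. Sections \ref{sec:af} and \ref{sec:ex} contain the proofs of Theorems \ref{thm:af} and \ref{thm:ex}.

\section{Ground state projections and edge algebras}\label{sec:edge}

We use the following theorem of Kastoryano and Lucia \cite{KL}. A finite range frustration free Hamiltonian as above is gapped if and only if there are $C\ge1$ and $\mu>0$ such that
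\begin{equation}\label{eq:glue}
\nn{G_IG_J-G_{I\cup J}}\le Ce^{-\mu|I\cap J|}
\end{equation}
for all overlapping finite intervals $I,J$. Taking strong limits, we may allow $I$ and $J$ to be infinite.

\subsection{Compressed observables}

Let $\cL=\overline{G_{<0}\cA_{<0}G_{<0}}$ be the left counterpart of $\cE$. Consider a system made of the left half-chain of $H_i$, a \emph{middle space} $\bC^N$, and the right half-chain of $H_j$. Let $\mathfrak A$ be its algebra of observables, and set
\[
\Pi_{a,b}=G^i_{[-a,0)}\otimes1\otimes G^j_{[0,b)},\qquad\Pi=\Pi_{\infty,\infty}.
\]
A single half-chain is the special case where the other factors are trivial.

\begin{lem}\label{lem:comp}
Let $Z$ be supported within $r$ sites of the middle.
\begin{enumerate}
\item[(1)] For $r\le s\le a,b\le\infty$, we have
\[
\nn{(\Pi_{s,s}-\Pi_{a,b})Z\Pi_{a,b}}\le Ce^{-\mu(s-r)}\nn Z.
\]
Hence $\Pi_{s,s}Z\Pi_{s,s}$ commutes with $\Pi_{a,b}$ up to an error of this form.
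\item[(2)] $\nn{\Pi_{a,b}Z\Pi_{a,b}}$ decreases to $\nn{\Pi Z\Pi}$ as $a,b\to\infty$.
\item[(3)] $\overline{\Pi\mathfrak A\Pi}$ is a nuclear $C^*$-algebra, naturally isomorphic to $\cL_i\otimes\Mat_N\otimes\cE_j$. Its states correspond to the states of $\mathfrak A$ with $\omega(\Pi)=1$. The compressions of local contractions are dense in its unit ball.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The range of $Z\Pi_{a,b}$ lies in that of $G^i_{[-a,-r)}G^j_{[r,b)}$. Apply \eqref{eq:glue} on each side.

(2) For $Z\ge0$, take a weak-$*$ limit of states supported in $\Pi_{a,b}$ which attain the norms. In general,
\[
\nn{\Pi_{a,b}Z\Pi_{a,b}}^2\le\nn{\Pi_{a,b}Z^*\Pi_{s,s}Z\Pi_{a,b}}\qquad(a,b\ge s).
\]
Let $a,b\to\infty$, and then let $s\to\infty$ using (1).

(3) By (1), $\Pi Z'\Pi Z\Pi$ is the norm limit of $\Pi Z'\Pi_{s,s}Z\Pi$. So $\mathcal D=\overline{\Pi\mathfrak A\Pi}$ is a $C^*$-algebra. A state of $\mathcal D$, composed with the compression, is a state of $\mathfrak A$ with value one on every $\Pi_{a,b}$. Hence the states of $\mathcal D$ are the restrictions of the normal states of $\Pi\mathfrak A^{**}\Pi$, and $\mathcal D^{**}\cong\Pi\mathfrak A^{**}\Pi$. This is a corner of an injective von Neumann algebra, so $\mathcal D$ is nuclear.

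In particular $\cL_i$ and $\cE_j$ are nuclear, and their tensor product with $\Mat_N$ maps onto $\mathcal D$. All product states factor through this map, so it is injective. The last statement follows from (2), on replacing $Z$ by $\Pi_{s,s}Z\Pi_{s,s}$.
\end{proof}

By \eqref{eq:glue}, $G_{\ge0}$ is the norm limit of $G_{\ge1}G_{[0,t)}G_{\ge1}$, so $\lambda$ is an isomorphism onto a corner. There is a similar map $\lambda_L:\cL\to\cL\otimes\Mat_d$. Likewise $p:=G_\bZ$ belongs to $\cL\otimes\cE$. Regarding one site as the middle space, we see that
\begin{equation}\label{eq:p}
(\id\otimes\lambda)(p)=(\lambda_L\otimes\id)(p).
\end{equation}
Set
\[
y_t=G_{\ge0}G_{[-t,t)}G_{\ge0}\in\cA_{[-t,0)}\otimes\cE.
\]
Then $\nn{p-G_{<0}y_tG_{<0}}\le Ce^{-\mu t}$. For $Z\in\Mat_N\otimes\cA_{[0,r)}$ and $n\ge r+t$, we also have
\begin{equation}\label{eq:fact}
\nn{(\id\otimes\lambda^n)(G_{\ge0}ZG_{\ge0})-G_{[0,n)}\,Z\,\tau_n(y_t)\,G_{[0,n)}}\le Ce^{-\mu t}\nn Z.
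\end{equation}
Indeed, $G_{\ge0}$ is within $Ce^{-\mu t}$ of $G_{[n-t,n+t)}G_{[0,n)}G_{\ge n}$, and the first and last factors commute with $Z$.

\subsection{Extension of edge states to the bulk}

An edge ground state need not be the restriction of a bulk ground state. The next lemma shows that this only matters near the edge.

\begin{lem}\label{lem:ext}
\begin{enumerate}
\item[(1)] Let $\omega_L$ be a faithful state of $\cL$. Then $e=(\omega_L\otimes\id)(p)$ generates $\cE$ as an ideal. The projection $\lambda(1)$ is full, and $\lambda_*$ is an order automorphism of $K_0(\cE)$.
\item[(2)] For all $y\ge0$ and $B\in\cA_{\ge y}$,
\[
\nn{BG_{\ge0}}\le C\nn{BG_\bZ}+Ce^{-\mu y}\nn B.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathcal I$ be the closed ideal generated by $e$. As $\omega_L$ is faithful, $p\in\cL\otimes\mathcal I$. Suppose that a state $\omega$ of $\cE$ vanishes on $\mathcal I$. Regard it as a state of $\cA_{\ge0}$, with GNS representation $\rho$. For $x\ge0$, let $\pi_x$ be the representation of $\cE$ on the range of $\rho(G_{\ge x})$ obtained by translation. Then $\pi_0(\mathcal I)=0$. Hence $G_\bZ$ vanishes in $\sigma\otimes\rho$ for every representation $\sigma$ of $\cA_{<0}$.

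A weak-$*$ limit point of $\omega\circ\tau_x$, $x\to\infty$, is a bulk ground state. It defines a state of $\cL\otimes\cE$ which has value one on $p$ and vanishes on $1\otimes\bigcap_x\ker\pi_x$. By nuclearity, $(\id\otimes\pi_x)(p)\ne0$ for some $x$. Thus $G_\bZ$ does not vanish in $\sigma'\otimes\rho|_{\cA_{\ge x}}$ for some representation $\sigma'$ of $\cA_{<x}$. Since $\cA_{[0,x)}$ is a full matrix algebra, this representation is a multiple of one of the form $\sigma\otimes\rho$. This contradiction proves $\mathcal I=\cE$.

By \eqref{eq:p}, $(\lambda_L\otimes\id)(p)\le1\otimes\lambda(1)$. A quotient of $\cE$ in which $\lambda(1)$ vanishes therefore kills $p$, and so is zero. Thus $\lambda$ is an isomorphism onto a full corner.

(2) By (1), there are finitely many $B_k$ in some $\cA_{[0,r)}$ with
\[
\sum_kG_{\ge0}B_k^*eB_kG_{\ge0}\ge3G_{\ge0}.
\]
Let $\Omega$ be the GNS vector of $\omega_L$, as a state of $\cA_{<0}$. For $r\le s\le y\le\infty$ and $\xi$ in the range of $G_{[0,y)}$, \eqref{eq:glue} gives
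\begin{equation}\label{eq:ext}
\nn{(G_{[-s,s)}-G_{<y})(\Omega\otimes B_k\xi)}\le Ce^{-\mu s}\nn\xi,
\end{equation}
where $G_{<\infty}=G_\bZ$. The local operator
\[
c_s=\sum_kB_k^*(\omega_L\otimes\id)(G_{[-s,s)})B_k
\]
satisfies $G_{\ge0}c_sG_{\ge0}\ge3G_{\ge0}$. Fix $s$ large. Lemma \ref{lem:comp}(2), applied to $\nn{c_s}-c_s$, gives $G_{[0,y)}c_sG_{[0,y)}\ge2G_{[0,y)}$ for large $y$. With \eqref{eq:ext}, we obtain
\[
\nn\xi^2\le\sum_k\nn{G_{<y}(\Omega\otimes B_k\xi)}^2.
\]
Take $\xi=B\psi$, with $\psi$ a unit vector in the range of $G_{\ge0}$. The operator $B$ commutes with $G_{<y}$ and $B_k$. Moreover $G_{<y}(\Omega\otimes B_k\psi)$ is within $Ce^{-\mu y}$ of $G_\bZ(\Omega\otimes B_k\psi)$, by \eqref{eq:glue}. This proves (2) for large $y$. The remaining $y$ are absorbed in $C$.
\end{proof}

\subsection{Interfaces and the proof of Theorem \ref{thm:main}}

A morphism $\theta$ from $\cE_i$ to $\cE_j$ defines a projection
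\[
q(\theta)=(\id\otimes\theta)(p_i)\in\cL_i\otimes\Mat_N\otimes\cE_j.
\]
We think of it as the ground state projection of an interface between the two chains. We write $\theta\simeq\theta'$ if $q(\theta)$ and $q(\theta')$ are Murray--von Neumann equivalent. This relation has three properties.
\begin{enumerate}
\item[(P1)] Weak equivalence implies $\simeq$.
\item[(P2)] $\theta\simeq\theta'$ implies $\eta\theta\simeq\eta\theta'$ for every morphism $\eta$.
\item[(P3)] $\theta\simeq\theta'$ if and only if $\theta\lambda_i\simeq\theta'\lambda_i$.
\end{enumerate}
Property (P1) holds because close projections are equivalent, and (P2) is clear. For (P3), note that $q(\theta\lambda_i)=(\lambda_L\otimes\id)(q(\theta))$ by \eqref{eq:p}, and that $\lambda_L$ is an isomorphism onto a corner.

\begin{defn}[\textit{Condition $(*)$}]
The pair $H_0,H_1$ satisfies \textit{Condition $(*)$} if there are $\ell\ge1$ and morphisms $\phi_i$ from $\cE_i$ to $\cE_j$ such that, for $\{i,j\}=\{0,1\}$,
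\[
\phi_j\phi_i\simeq\lambda_i^\ell,\qquad\phi_i\lambda_i^\ell\simeq\lambda_j^\ell\phi_i.
\]
\end{defn}

\begin{prop}\label{prop:nec}
In Theorem \ref{thm:main}, (i) implies Condition $(*)$, and (ii) implies (iii). If (i) holds and one edge algebra is AF, then so is the other.
\end{prop}

\begin{prop}\label{prop:suf}
Condition $(*)$ implies (ii) of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications (ii)$\Rightarrow$(i) and (iii)$\Rightarrow$(iv) are trivial. Under (iv), both $\phi_i\lambda_i^\ell$ and $\lambda_j^\ell\phi_i$ are weakly equivalent to $\phi_i\phi_j\phi_i$. So (iv) implies Condition $(*)$ by (P1). The two propositions give the remaining implications.
\end{proof}

\section{From phases to edge systems}\label{sec:nec}

In this section we prove Proposition \ref{prop:nec}. Adding ancillas changes $\lambda$ only up to $\cong$. So we assume that both chains have on-site dimension $D$, and that $\alpha(G^0_\bZ)=G^1_\bZ$ for a flow $\alpha$.

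Let $\alpha_x$ be the flow on $\cA_{\ge x}$ generated by the terms supported in $[x,\infty)$. Set $\beta_x=\tau_{-x}\alpha_x\tau_x$, an automorphism of $\cA_{\ge0}$. We use two standard consequences of Lieb--Robinson bounds \cite{BMNS,NSY}.
\begin{enumerate}
\item[(L1)] Fix $R$, and let $A\in\cA_{[w,w+R]}$ be a contraction, $w\ge0$. Then $\beta_x^{\pm1}(A)$ is within $O(r^{-\infty})$ of $\cA_{[w-r,w+R+r]}$, and within $O(w^{-\infty})$ of $\tau_{-x}\alpha^{\pm1}\tau_x(A)$. The bounds are uniform in $x$, $w$ and $A$.
\item[(L2)] Identify $\cA_{\ge0}$ with $\Mat_{D^n}\otimes\cA_{\ge0}$ by splitting off $n$ sites. Then $\beta_x=\Ad u\circ(\id\otimes\beta_{x+n})$ for some unitary $u\in\cA_{\ge0}$.
\end{enumerate}

Let $\hE_i\subset\cA_{\ge0}^{**}$ be the closure of the increasing union of the algebras
\[
\overline{G^i_{\ge y}\cA_{\ge0}G^i_{\ge y}}\cong\Mat_{D^y}\otimes\cE_i,\qquad y\ge0.
\]
Each of them is a corner of $\hE_i$, and the inclusions between them are given by powers of $\lambda_i$. The algebra $\cA_{\ge0}$ multiplies $\hE_i$ into itself.

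\begin{lem}\label{lem:stable}
For each $y\ge0$,
\begin{equation}\label{eq:incl}
\lim_{z\to\infty}\sup_x\nn{(1-G^1_{\ge z})\,\beta_x(G^0_{\ge y})}=0.
\end{equation}
We have $\beta_x(\hE_0)=\hE_1$, and $\{\beta_x(A)\}_{x\in\bZ}$ is precompact for each $A\in\hE_0$. The same statements hold for $\beta_x^{-1}$, with $0$ and $1$ exchanged.
\end{lem}

\begin{proof}
By the gap of $H_1$, the square of the norm in \eqref{eq:incl} is at most
\[
\gamma^{-1}\sum_{X\subset[z,\infty)}\nn{\beta_x^{-1}(\Phi_1(X)^{1/2})\,G^0_{\ge y}}^2.
\]
Let $w=\min X$. By (L1), $\beta_x^{-1}(\Phi_1(X)^{1/2})$ is within $O(w^{-\infty})$ of an element of $\cA_{\ge w/2}$. It is also within $O(w^{-\infty})$ of an operator annihilating $G^0_\bZ$. Lemma \ref{lem:ext}(2), translated by $y$, shows that the summand is $O(w^{-\infty})$. This proves \eqref{eq:incl}, and its counterpart follows by symmetry.

Let $A\in\hE_0$ be a contraction, and let $\ep>0$. All the following choices are independent of $x$. By \eqref{eq:incl}, choose $z$ such that $\beta_x(A)$ is within $\ep$ of $G^1_{\ge z}\beta_x(A)G^1_{\ge z}$. By the counterpart of \eqref{eq:incl}, we have
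\[
\nn{(1-\beta_x(G^0_{\ge y}))G^1_{\ge z}}\le\ep
\]
for all large $y$. Choose such a $y$, and a local contraction $Z$, with $\nn{A-G^0_{\ge y}ZG^0_{\ge y}}\le\ep$. Then
\[
\nn{\beta_x(A)-G^1_{\ge z}\beta_x(Z)G^1_{\ge z}}\le4\ep.
\]
Hence $\beta_x(A)\in\hE_1$. The set $\{\beta_x(Z)\}_x$ is precompact by (L1), so $\{\beta_x(A)\}_x$ is precompact. The argument for $\beta_x^{-1}$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nec}]
The algebra $\cE_i$ is AF if and only if $\hE_i$ is. So the last statement follows from Lemma \ref{lem:stable}.

Choose $s\ge1$ so that the norm in \eqref{eq:incl} and its counterpart are less than one for $y=0$, $z=s$ and all $x$. Polar decomposition gives partial isometries $v_x\in\hE_1$ with
\[
v_x^*v_x=\beta_x(G^0_{\ge0}),\qquad v_xv_x^*\le G^1_{\ge s}.
\]
Define
\[
\phi_0^x=\Ad v_x\circ\beta_x:\cE_0\to\Mat_{D^s}\otimes\cE_1,
\]
and define $\phi_1^x$ from $\beta_x^{-1}$ in the same way. We claim that
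\begin{equation}\label{eq:rel}
\phi_i^{x+n}\lambda_i^n\cong\lambda_j^n\phi_i^x,\qquad\phi_j^{x+s}\phi_i^x\cong\lambda_i^{2s}.
\end{equation}
Take $i=0$. By (L2), both sides of the first relation are the restriction of $\beta_x$ to $\cE_0$, conjugated by a partial isometry into the corner of $\hE_1$ given by $G^1_{\ge s+n}$. Similarly, both sides of the second relation are the inclusion $\cE_0\subset\hE_0$, conjugated by a partial isometry into the corner given by $G^0_{\ge2s}$. This proves the claim.

If the flow is periodic, take $s$ to be a multiple of the period and choose $\phi_i^x$ periodically in $x$. Then \eqref{eq:rel} gives (iii) with $\ell=2s$.

In general, $q(\phi_0^x)$ is equivalent to $(\id\otimes\beta_x)(p_0)$ in $\cL_0\otimes\hE_1$. The latter projections form a precompact set. So the $\phi_0^x$ fall into finitely many $\simeq$-classes, and so do the $\phi_1^x$. By (P2), \eqref{eq:rel} and (P3),
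\[
\phi_i^x\simeq\phi_i^y\quad\Longrightarrow\quad\phi_i^{x+1}\simeq\phi_i^{y+1}.
\]
The sequence of classes is thus a two-sided orbit of a map on a finite set, and hence is periodic.

Enlarge $s$ to a multiple of both periods, keeping the same $v_x$. This composes each $\phi_i^x$ on the left with a power of $\lambda_j$, and preserves periodicity. Set $\phi_i=\phi_i^0$ and $\ell=2s$. Then
\[
\phi_j\phi_i\simeq\phi_j^0\phi_i^{-s}\cong\lambda_i^\ell,\qquad\phi_i\lambda_i^\ell\simeq\phi_i^\ell\lambda_i^\ell\cong\lambda_j^\ell\phi_i.
\]
This is Condition $(*)$.
\end{proof}

\section{Local rigidity of ground state structures}\label{sec:rig}

In this section $(G_I)$ and $(F_I)$ are two families of projections in one spin chain, indexed by finite intervals. We assume that $G_I,F_I\in\cA_I$ decrease with $I$ and are translation covariant. We write $\cS(G)$ for the set of states with $\omega(G_I)=1$ for all $I$, and define $\cS(F)$ likewise.

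\begin{prop}\label{prop:rig}
There is $\delta_0>0$, independent of the on-site dimension, with the following property. Suppose that for some $\delta\le\delta_0$:
\begin{enumerate}
\item[(M)] $\nn{G_IG_J-G_{I\cup J}}\le\delta^{|I\cap J|}$ whenever $I\cap J\ne\emptyset$, and the same holds for $F$;
\item[(N)] $\nn{(1-F_{[0,1]})G_{[-1,2]}}\le\delta$ and $\nn{(1-G_{[0,1]})F_{[-1,2]}}\le\delta$.
\end{enumerate}
Then $\cS(G)\circ\alpha=\cS(F)$ for a translation invariant exponential flow $\alpha$.
\end{prop}

The idea is to put $F$ on the left of a point and $G$ on the right, and to sweep the point through the chain with unitaries close to the identity.

Throughout this section $C$ is universal, and $A\approx B$ means $\nn{A-B}\le C\delta$. We also use the norm
\[
\nn A_*=\inf\Big\{\sum_{r\ge0}16^r\nn{A_r}\ :\ A=\sum_rA_r,\ A_r\in\cA_{[-r,r]}\Big\}.
\]
It defines a Banach $*$-algebra. We write $A\approx_*B$ if $\nn{A-B}_*\le C\delta$. On $\cA_{[-4,4]}$ the relations $\approx$ and $\approx_*$ agree.

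\subsection{Moving the interface by one site}

\begin{lem}\label{lem:g}
There is a projection $g\in\cA_{[-4,4]}$ such that
\[
Y_{x,y}:=F_{[-4,x]}G_{[y,4]}\approx g\qquad(-3\le y<x\le3).
\]
\end{lem}

\begin{proof}
For $x\le2$, (N) gives $G_{[y,4]}\approx F_{[x,x+1]}G_{[y,4]}$. Then (M) gives $Y_{x,y}\approx Y_{x+1,y}$. In the same way, $Y_{x,y}\approx Y_{x,y-1}$ for $y\ge-2$. So all the $Y_{x,y}$ are close to $Y:=Y_{0,-1}$.

Since $G_{[-1,4]}Y_{-2,-3}=Y_{-2,-3}$, we have $Y\approx G_{[-1,4]}Y=Y^*Y$. Hence $Y\approx Y^*\approx Y^2$, and we can take $g=\chi(Y^*Y)$.
\end{proof}

Fix a long interval $\Lambda=[a,b]$, and define the projections
\[
Q_x=\chi\big(F_{[a,x]}G_{[x-1,b]}F_{[a,x]}\big)\le F_{[a,x]}G_{[x+1,b]}.
\]

\begin{lem}\label{lem:step}
For $a+4\le x\le b-4$, there are a self-adjoint $K_x^\Lambda\in\cA_\Lambda$ and a projection $e_x\in\cA_\Lambda$ such that
\[
e^{iK_x^\Lambda}Q_{x-1}e^{-iK_x^\Lambda}=Q_x=e_xF_{[a,x-1]}G_{[x+1,b]},
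\]
\[
\tau_{-x}(K_x^\Lambda)\approx_*0,\qquad\tau_{-x}(e_x)\approx_*g.
\]
As $a\to-\infty$ and $b\to\infty$, $K_x^\Lambda$ converges in norm to $\tau_x(K)$, with $K$ independent of $x$.
\end{lem}

\begin{proof}
We may take $x=0$. Set
\[
P_s=F_{[-s,-1]\cap\Lambda}\,G_{[1,s]\cap\Lambda},\qquad\Delta_s=P_s-P_{s+1},\qquad P=F_{[a,-1]}G_{[1,b]}.
\]
Consider the pinching
\[
D(A)=PAP+\sum_{s\ge4}\Delta_sA\Delta_s=P_4AP_4-\sum_{s\ge4}(\Delta_sAP_{s+1}+P_{s+1}A\Delta_s).
\]
It satisfies $D(A)P=PD(A)=PAP$.

Let $A\in\cA_{[-r,r]}$. As in Lemma \ref{lem:comp}(1), (M) gives
\[
\nn{\Delta_sAP_{s+1}}\le2\delta^{s-r}\nn A\qquad(s\ge r).
\]
In the second formula for $D(A)$, the term $P_4AP_4$ and the terms with $s<r$ add up to a pinching of $A$ supported in $[-\max(r,4),\max(r,4)]$. It follows that $\nn{D(A)}_*\le C\nn A_*$. It also follows that $D(A)\approx_*P_4AP_4$ for contractions $A\in\cA_{[-3,3]}$.

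For $y\in\{-2,-1\}$, set
\begin{align*}
\widehat G_y&=G_{[y,1]}+\sum_{s=2}^b\big(G_{[y,s]}-G_{[1,s]}G_{[y,s-1]}G_{[1,s]}\big),\\
\widehat F&=F_{[-1,0]}+\sum_{s=2}^{-a}\big(F_{[-s,0]}-F_{[-s,-1]}F_{[-s+1,0]}F_{[-s,-1]}\big).
\end{align*}
By (M), the $s$-th terms have norm at most $\delta^{s-1}$. Thus $\widehat G_y\approx_*G_{[y,1]}$ and $\widehat F\approx_*F_{[-1,0]}$. After compression by $P$ the sums telescope, so
\[
P\widehat G_yP=PG_{[y,b]}P,\qquad P\widehat FP=F_{[a,0]}G_{[1,b]}.
\]
The self-adjoint operators
\[
Z_-=D(\widehat G_{-2}),\qquad Z_+=D(\widehat F)D(\widehat G_{-1})D(\widehat F)
\]
commute with $P$, and
\[
Z_-P=F_{[a,-1]}G_{[-2,b]}F_{[a,-1]},\qquad Z_+P=F_{[a,0]}G_{[-1,b]}F_{[a,0]}.
\]
By the estimates on $D$, (M) and Lemma \ref{lem:g},
\[
Z_-\approx_*Y_{-1,-2}Y_{-1,-2}^*\approx_*g,\qquad Z_+\approx_*Y_{0,-1}Y_{0,-1}^*\approx_*g.
\]
Now $g$ is a projection with $\nn g_*\le16^4$. Expanding the resolvents of $Z_\pm$ around that of $g$, we find that $e_\pm:=\chi(Z_\pm)\approx_*g$. Moreover $Q_{-1}=e_-P$ and $Q_0=e_+P$.

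The operator $S=e_+e_-+(1-e_+)(1-e_-)$ satisfies $S\approx_*1$ and $Se_-=e_+S$, and it commutes with $P$. Power series in the Banach algebra give
\[
S(S^*S)^{-1/2}=e^{iK_0^\Lambda},\qquad K_0^\Lambda\approx_*0.
\]
This unitary conjugates $Q_{-1}$ to $Q_0$. Set $e_0=e_+$.

Each term in the series for $D$, $\widehat G_y$ and $\widehat F$ is independent of $\Lambda$ once $\Lambda$ is large. The tails are uniformly small. This gives the convergence.
\end{proof}

\subsection{Sequential products of small unitaries}

\begin{lem}\label{lem:sweep}
Let $K_y$ be self-adjoint with $\nn{\tau_{-y}(K_y)}_*<1/8$. Then for $x\le z$, $t\in[0,1]$ and $n\ge0$, the operator
\[
\Ad\big(e^{itK_z}\cdots e^{itK_{x+1}}\big)(K_x)
\]
is within $2^{-n}$ of $\cA_{[x-n,x+n]}$.
\end{lem}

\begin{proof}
Take $x=0$. Write $K_y=\sum_rK_{y,r}$, with self-adjoint $K_{y,r}\in\cA_{[y-r,y+r]}$ and $\sum_r16^r\nn{K_{y,r}}\le1/8$. Telescoping over the partial sums gives
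\[
\Ad e^{itK_y}=\id+\sum_rT_{y,r},\qquad\nn{T_{y,r}}\le2\nn{K_{y,r}}.
\]
Here $T_{y,r}$ acts only on the sites in $[y-r,y+r]$, and it kills operators supported outside this interval.

Just before the $y$-th unitary is applied, give a term $B\in\cA_{[-n,n]}$ the weight
\[
2^n(1+2^{n-y})\nn B.
\]
When $y$ is increased by one, the weight of $B$ itself drops by $2^{2n-y-1}\nn B$.

The new term $T_{y,r}(B)$ vanishes unless $y\le n+r$. In that case it lies in $\cA_{[-n',n']}$, where $n'=\max(n,y+r)$ satisfies $y\le n'\le n+2r$. Its weight is at most
\[
2\cdot2^{2n'-y}\cdot2\nn{K_{y,r}}\nn B\le4\cdot16^r\nn{K_{y,r}}\,2^{2n-y}\nn B.
\]
The sum over $r$ is at most $2^{2n-y-1}\nn B$. So the total weight never increases. For $K_0$ and $y=1$ it is at most one, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rig}]
Set
\[
U_\Lambda(t)=e^{itK^\Lambda_{b-4}}\cdots e^{itK^\Lambda_{a+5}},\qquad U=U_\Lambda(1).
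\]
Then $UQ_{a+4}U^*=Q_{b-4}$. We have $\partial_tU_\Lambda(t)=i\sum_xL_x^\Lambda(t)U_\Lambda(t)$, where $L_x^\Lambda(t)$ is the operator of Lemma \ref{lem:sweep} with $z=b-4$.

These operators are exponentially localized, uniformly in $\Lambda$. In particular, the $y$-th unitary changes $L^\Lambda_x(t)$ by $O(2^{-(y-x)/2})$. By Lemma \ref{lem:step}, $L_x^\Lambda(t)$ therefore converges, uniformly in $t$, to $\tau_x(L(t))$ with $L(t)$ independent of $x$. Local convergence of uniformly decaying interactions implies convergence of their dynamics \cite{NSY}. Thus $\Ad U^*$ converges pointwise in norm to a translation invariant exponential flow $\alpha$, and $\Ad U$ converges to $\alpha^{-1}$.

Let $\omega\in\cS(G)$ have GNS vector $\psi$. Fix a finite interval $J$, and set $E=\alpha(1-F_J)$. We show that $E\psi=0$.

By Lemma \ref{lem:step}, $Q_{a+4}\psi=T\psi$, where $T=e_{a+4}F_{[a,a+3]}$. For large $\Lambda$ we have $Q_{b-4}\le F_J$, so
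\[
U^*(1-F_J)U\,T\psi=0.
\]
Hence $ET\psi\to0$. The contractions $T$ are uniformly localized near $a$, so $\nn{[E,T]}\to0$, and $TE\psi\to0$.

On the other hand, $T\approx\tau_{a+4}(Y_{0,-1})F_{[a,a+3]}$. By (M) and (N), this gives
\[
TG_{[a-1,a+9]}\approx G_{[a-1,a+9]}.
\]
As $G_{[a-1,a+9]}E\psi\to E\psi$, we conclude that $\nn{E\psi}\le C\delta\nn{E\psi}$. Thus $E\psi=0$, and $\omega\circ\alpha\in\cS(F)$.

For $\omega\in\cS(F)$, argue at the other end of $\Lambda$, with
\[
E=\alpha^{-1}(1-G_J),\qquad T=e_{b-4}G_{[b-3,b]}.
\]
Here $Q_{b-4}\psi=T\psi$, $Q_{a+4}\le G_J$, and $TF_{[b-9,b+1]}\approx F_{[b-9,b+1]}$. The same steps give $\omega\circ\alpha^{-1}\in\cS(G)$.
\end{proof}

\section{From edge systems to phases}\label{sec:suf}

In this section we prove Proposition \ref{prop:suf}. We create a long domain of $H_1$ inside each block of $H_0$, and a long domain of $H_0$ inside each block of $H_1$. The two resulting chains are locally close, so Proposition \ref{prop:rig} applies.

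Assume Condition $(*)$. We may use the same matrix size $N$ for $\phi_0$ and $\phi_1$. By (P2), (P3) and induction, $\lambda_j^m\phi_i\simeq\phi_i\lambda_i^m$ for every multiple $m$ of $\ell$. Therefore
\begin{equation}\label{eq:bubble}
\phi_j\lambda_j^m\phi_i\simeq\lambda_i^{m+\ell}.
\end{equation}
Fix a small $\ep>0$. In this section $A\approx B$ means $\nn{A-B}\le C\ep$, where $C$ is independent of $\ep$ and of all the lengths chosen below.

\subsection{Chains with interfaces}

\begin{lem}\label{lem:fin}
In the setting of Lemma \ref{lem:comp}, consider two middle spaces and local self-adjoint contractions $Z,Z'$ on the two systems. Suppose that $\Pi Z\Pi\approx q$ and $\Pi Z'\Pi\approx q'$ for equivalent projections $q,q'$. Then there is a local contraction $w$ from the first system to the second such that, for all large $a,b$, the operators $X=\Pi_{a,b}Z\Pi_{a,b}$ and $X'=\Pi_{a,b}Z'\Pi_{a,b}$ satisfy
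\[
X^2\approx X,\qquad X'^2\approx X',\qquad wXw^*\approx X',\qquad w^*X'w\approx X.
\]
\end{lem}

\begin{proof}
Pass to the direct sum of the middle spaces. Choose a local contraction $w$ whose compression is within $\ep$ of a partial isometry from $q$ to $q'$. Replace $w,Z,Z'$ by their compressions by $\Pi_{s,s}$, with $s$ large. By Lemma \ref{lem:comp}(1), they then commute up to $\ep$ with every $\Pi_{a,b}$, $a,b\ge s$.

Each relation now says that the compression of a fixed local operator, such as $wZw^*-Z'$, is small. This is true for $a=b=\infty$. By Lemma \ref{lem:comp}(2), it is true for large $a,b$.
\end{proof}

Choose $t$ with $Ce^{-\mu t}\le\ep$ in the estimates of Section \ref{sec:edge}. Choose self-adjoint contractions
\[
z_i\in\cA^i_{[-t,0)}\otimes\Mat_N\otimes\cA^j_{[0,r)},\qquad r\ge t,
\]
such that
\begin{equation}\label{eq:z}
G^j_{\ge0}z_iG^j_{\ge0}\approx(\id\otimes\phi_i)(y^i_t).
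\end{equation}
Then $\Pi z_i\Pi\approx q(\phi_i)$. Set $x_i=\Pi_{s,s}z_i\Pi_{s,s}$. We take $s\ge r$ so large that $Ce^{-\mu(s-r-\ell)}\le\ep$. In particular, $x_i$ almost commutes with $\Pi_{a,b}$ for $a,b\ge s$.

A \emph{pattern} $P$ is a finite sequence of segments of the two chains, of alternating types, with a copy of $\bC^N$ between consecutive segments. We write $(a|b)$, $(a|m|b)$, and so on, listing the lengths. Let $\Pi_P$ be the product of the ground state projections of the segments. Let $\xi_P$ be the product of the $x_i$ placed at the interfaces, where $i$ is the type on the left. Define
\[
X_P=\Pi_P\xi_P\Pi_P.
\]
We only use patterns with at most sixteen interfaces. When all segments are long enough, the factors of $\xi_P$ have disjoint supports and almost commute with $\Pi_P$. By Lemma \ref{lem:comp}(2), they also satisfy $\Pi_Px_i^2\approx\Pi_Px_i$. Hence
\begin{equation}\label{eq:pat}
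X_P\approx\Pi_P\xi_P\approx X_P^2,\qquad Q_P:=\chi(X_P)\approx X_P.
\end{equation}

We need two operations on patterns.

\medskip\noindent\emph{Moving an interface.}
Compare $(a+\ell|b)$ and $(a|b+\ell)$, with type $i$ on the left. In each of them, include the extra $\ell$ sites in the middle space. By \eqref{eq:glue} and the choice of $s$, both operators $X_P$ are then $\approx\Pi_{a,b}x_i\Pi_{a,b}$, for $s\le a,b\le\infty$.

For $a=b=\infty$, they approximate $q(\phi_i\lambda_i^\ell)$ and $q(\lambda_j^\ell\phi_i)$ respectively. These projections are equivalent by Condition $(*)$. Lemma \ref{lem:fin} gives a local contraction $w$ such that
\begin{equation}\label{eq:move}
wX_Pw^*\approx X_{P'},\qquad w^*X_{P'}w\approx X_P,
\end{equation}
where $P=(a|b+\ell)$, $P'=(a+\ell|b)$, and $a,b$ are large.

The same relations hold if a further long segment is attached on the left. This multiplies $X_P$ and $X_{P'}$, up to $\approx$, by one ground state projection and one $x_j$, and both commute with $w$.

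Fix a multiple $m\ge2s$ of $\ell$ such that \eqref{eq:pat} and these relations hold whenever all the lengths involved are at least $m$.

\medskip\noindent\emph{Creating two interfaces.}
Consider $(a|m|b)$ with outer type $i$. We claim that
\begin{equation}\label{eq:fuse}
X_{(\infty|m|\infty)}\approx q(\phi_j\lambda_j^m\phi_i).
\end{equation}
Indeed, \eqref{eq:fact} gives
\[
q(\lambda_j^m\phi_i)\approx G^i_{<0}G^j_{[0,m)}\,z_i\,\tau_m(y^j_t)\,G^j_{[0,m)}G^i_{<0}.
\]
Apply $\id\otimes\phi_j$, and use \eqref{eq:z} for $z_j$. The result is $\approx\Pi_Pz_iz_j\Pi_P$, which equals $X_P$. This proves \eqref{eq:fuse}.

Next consider a single segment of type $i$ and length $a+m+\ell+b$, with its $m+\ell$ central sites as the middle space. By \eqref{eq:glue}, its ground state projection is $\approx\Pi_{a,b}Z\Pi_{a,b}$. Here $Z$ is the ground state projection of the middle together with $t$ sites on each side. For $a=b=\infty$, this approximates $q(\lambda_i^{m+\ell})$.

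By \eqref{eq:bubble}, \eqref{eq:fuse} and Lemma \ref{lem:fin}, the relations \eqref{eq:move} hold for this segment $P$ and for $P'=(a|m|b)$. They hold with another fixed local contraction $w$, and for all large $a,b$.

\subsection{Growing a domain inside a block}

Let $k$ be a large multiple of $4\ell$, and set $L=2k+\ell$. A \emph{cell of type $i$} is the pattern $(k/2\,|\,k\,|\,k/2)$ with outer type $i$. Let $Q^i$ be its projection from \eqref{eq:pat}.

\begin{lem}\label{lem:cell}
For large $k$, there is a partial isometry $W_i$ with $W_i^*W_i=G^i_{[0,L)}$ and $W_iW_i^*=Q^i$ such that
\[
\nn{W_iZW_i^*-Q^iZQ^i}\le\ep\nn Z
\]
for every $Z$ acting on the first $t$ sites, the last $t$ sites, and an arbitrary auxiliary space.
\end{lem}

\begin{proof}
Start with the segment of length $L$. Create two interfaces to reach $(k/2\,|\,m\,|\,3k/2-m)$. Then move the second interface $(k-m)/\ell$ times, to reach the cell.

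Let $Q,Q'$ be the projections before and after one step. By \eqref{eq:move}, $B=Q'wQ$ satisfies $B^*B\approx Q$ and $BB^*\approx Q'$. So its polar part $V$ is a partial isometry from $Q$ onto $Q'$. Let $W_i$ be the product of all these $V$. It is an exact partial isometry with the required initial and final projections.

Let $\Gamma$ be the product of the ground state projections of the first and last $k/4$ sites, and set $\widehat Z=\Gamma Z\Gamma$. As in Lemma \ref{lem:comp}(1), $\widehat Z$ commutes with each of the $\Pi_P$ used above up to
\[
\eta=Ce^{-\mu(k/4-t)}\nn Z.
\]
For large $k$, it commutes exactly with the $x_0$, $x_1$ and $w$ that occur, because the supports are disjoint.

The spectra of $X_P$ and $B^*B$ lie near $\{0,1\}$. Both $\chi(X_P)$ and the inverse square root in $V$ are therefore given by Cauchy integrals over fixed contours. It follows that $\nn{\widehat ZV-V\widehat Z}\le C\eta$ at each step. Summing over the steps gives
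\[
\nn{\widehat ZW_i-W_i\widehat Z}\le Ck\eta\le\ep\nn Z
\]
for large $k$. Finally, $G^i_{[0,L)}$ and $Q^i$ are both dominated by $\Gamma$. So $\widehat Z$ may be replaced by $Z$ in the compressions.
\end{proof}

Let $n\le8$, and let $P$ be the pattern obtained by joining $n$ cells of type $i$, merging adjacent half segments. We claim that
\begin{equation}\label{eq:cells}
W_i^{\otimes n}\,G^i_{[0,nL)}\,(W_i^*)^{\otimes n}\approx X_P.
\end{equation}
Let $Z$ be the product of the ground state projections of the $2t$ sites around each of the $n-1$ junctions. By \eqref{eq:glue}, $G^i_{[0,nL)}$ is close to the compression of $Z$ by $(G^i_{[0,L)})^{\otimes n}$. Apply Lemma \ref{lem:cell} to one cell at a time. The left side of \eqref{eq:cells} is then $\approx(Q^i)^{\otimes n}Z(Q^i)^{\otimes n}$.

Let $\Pi'$ be the product of the segment projections of the separate cells. By \eqref{eq:glue}, $\Pi'Z\Pi'\approx\Pi_P$. With \eqref{eq:pat}, we obtain
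\[
(Q^i)^{\otimes n}Z(Q^i)^{\otimes n}\approx\xi_P\Pi'Z\Pi'\xi_P\approx\xi_P\Pi_P\xi_P\approx X_P,
\]
which proves the claim.

If $P'\subset P$ is a subpattern whose ends are midpoints of segments, then $\Pi_P\le\Pi_{P'}$. Hence
\begin{equation}\label{eq:sub}
X_{P'}X_P\approx\Pi_P\xi_{P'}\xi_P\approx X_P.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:suf}]
Consider the infinite alternating pattern in which every segment has length $k$. Cut it at the midpoints of all segments. The pieces have Hilbert spaces $\mathcal K$ and $\mathcal K'$, alternately. The cells of type $0$ are $\mathcal K\otimes\mathcal K'$, and those of type $1$ are $\mathcal K'\otimes\mathcal K$.

Choose $D\ge\max(d_0,d_1,\dim\mathcal K,\dim\mathcal K')$, and add ancillas to both Hamiltonians. Embed the infinite pattern in the same chain as follows. Place the copies of $\mathcal K$ at the sites $nL$ and the copies of $\mathcal K'$ at the sites $nL+1$. Put a fixed unit vector at all other sites. A cell of type $i$ then occupies the block $[nL+i,(n+1)L+i)$.

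Extend $W_i$ to a unitary on this block. Conjugation by the product of these unitaries over all $n$ is a periodic finite range flow $\gamma_i$.

Now group the sites in $[2nL,2(n+1)L)$ into one coarse site. For an interval $I$ of coarse sites, set
\[
G_I=\gamma_0(G^0_I),\qquad F_I=\gamma_1(G^1_{I'}),
\]
where $I'$ is the union of the $2|I|-1$ blocks of type $1$ contained in $I$. By \eqref{eq:glue}, both families satisfy (M) with $\delta=Ce^{-\mu L}$. By \eqref{eq:cells} and \eqref{eq:sub}, they satisfy (N) with $\delta=C\ep$.

For small $\ep$ and large $k$, Proposition \ref{prop:rig} gives an exponential flow of period $2L$ relating $\cS(G)$ and $\cS(F)$. Since
\[
\cS(G)\circ\gamma_0=\cS_\bZ(H_0),\qquad\cS(F)\circ\gamma_1=\cS_\bZ(H_1),
\]
we obtain (ii) by composing the three flows, or their inverses.
\end{proof}

\section{The phases of commuting Hamiltonians}\label{sec:af}

We use the following form of Elliott's theorem \cite{El}. If $\cE$ and $\cE'$ are unital AF algebras, every positive homomorphism $K_0(\cE)\to K_0(\cE')$ is induced by a morphism. Two morphisms inducing the same map are approximately equivalent.

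\begin{proof}[Proof of Theorem \ref{thm:af}]
We begin with (2). Suppose that Theorem \ref{thm:main}(iii) holds. By Lemma \ref{lem:ext}, both products of $\phi_{0*}$ and $\phi_{1*}$ are order automorphisms. So $\phi_{0*}$ is an order isomorphism, and it intertwines $\lambda_{0*}^\ell$ and $\lambda_{1*}^\ell$.

Conversely, let $\Theta$ be such an isomorphism. Lift $\Theta\lambda_{0*}^\ell$ to $\phi_0$, and lift $\Theta^{-1}$ to $\phi_1$. Then Theorem \ref{thm:main}(iv) holds.

We turn to (1). The implication (b)$\Rightarrow$(c) is trivial.

(c)$\Rightarrow$(a). By Proposition \ref{prop:nec}, it suffices to treat a commuting $H$, of range $R$ say. Let $\mathcal C_n$ consist of the elements of $\cA_{[0,n)}$ which commute with all $\Phi(X)$, $X\subset[0,\infty)$. Multiplication by $G_{\ge0}$ is a $*$-homomorphism from the AF algebra $\overline{\bigcup_n\mathcal C_n}$ to $\cE$. It is onto, because
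\[
G_{[0,n+R)}AG_{[0,n+R)}\in\mathcal C_{n+R}\qquad(A\in\cA_{[0,n)}).
\]
Hence $\cE$ is AF.

(a)$\Rightarrow$(b). We first compute the invariant of $H_\sA$, for a matrix of size $s$. Its edge algebra is generated by the matrix units between paths of equal length $n$ with the same final vertex. For fixed $n$ these span a sum of $s$ matrix algebras. The inclusion into the next level has multiplicity matrix $\sA$. Thus
\[
K_0=\varinjlim(\bZ^s,\sA).
\]
Write $[v,n]$ for the class of $v\in\bZ^s$ at level $n$. The morphism $\lambda$ lowers the level by one, so $\lambda_*[v,n]=[\sA v,n]$.

Now let $\cE$ be the closure of an increasing sequence of unital finite dimensional subalgebras. Take $t$ large. Take a member $\mathcal F$ of the sequence such that $y_t$ is close to $\cA_{[-t,0)}\otimes\mathcal F$. Let $\iota:K_0(\mathcal F)=\bZ^s\to K_0(\cE)$ be the induced map.

Let $e$ be any projection in a matrix algebra over $\cE$. Approximate it by the compression of a local contraction, and apply \eqref{eq:fact}. For all large $n$, we find that $(\id\otimes\lambda^n)(e)$ is within $1/8$ of a matrix algebra over $\mathcal F$. It is therefore equivalent to a projection in that algebra. Hence
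\begin{equation}\label{eq:abs}
\lambda_*^n[e]\in\iota(\bZ_+^s)\qquad\text{for all large }n.
\end{equation}
Since $\ker\iota$ is finitely generated, there is a later member $\mathcal F'$ such that $\kappa:K_0(\mathcal F)\to K_0(\mathcal F')$ has kernel $\ker\iota$. Let $\iota':K_0(\mathcal F')\to K_0(\cE)$ be the induced map. By \eqref{eq:abs}, there are $k\ge1$ and a non-negative integer matrix $\mathsf B$ with $\lambda_*^k\iota'=\iota\mathsf B$.

Set $\sA=\mathsf B\kappa$. Then $\lambda_*^k\iota=\iota\sA$ and $\ker\iota\subset\ker\sA$. So
\[
[v,n]\longmapsto\lambda_*^{-kn}\iota(v)
\]
is a well-defined injection of $\varinjlim(\bZ^s,\sA)$ into $K_0(\cE)$. It maps the positive cone onto the positive cone by \eqref{eq:abs}, and it intertwines $\sA$ with $\lambda_*^k$.

Repeatedly deleting an index with a zero row or column does not change the ordered limit or its shift. So we may assume that $\sA$ has no such index. By (2), the $k$-fold blocking of $H$ is in the phase of $H_\sA$.
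\end{proof}

\section{A phase without commuting Hamiltonians}\label{sec:ex}

In this section $H$ is the Hamiltonian of Theorem \ref{thm:ex}. We read a configuration $s=(s_0,\dots,s_{N-1})\in\{0,1,2\}^N$ as a binary expansion with the extra digit $2$. Set
\[
X(s)=\sum_l2^ls_l,\qquad w(s)=\prod_l\binom2{s_l},\qquad\Psi_X=\sum_{X(s)=X}\sqrt{w(s)}\,\ket s.
\]

\begin{lem}\label{lem:ker}
The vectors $\Psi_X$, $0\le X\le2^{N+1}-2$, form an orthogonal basis of $\ker H_{[0,N)}$.
\end{lem}

\begin{proof}
The vector $\sum_sf(s)\sqrt{w(s)}\ket s$ has zero energy if and only if $f$ is invariant under the moves
\[
(2,0)\leftrightarrow(0,1),\qquad(2,1)\leftrightarrow(0,2).
\]
These moves preserve $X(s)$. Performed from left to right as written, they lower the digit sum. They therefore end in a string of $j$ digits from $\{0,1\}$ followed by $N-j$ digits $2$.

For each $j$, the values of these strings fill the interval $[2^{N+1}-2^{j+1},2^{N+1}-2^j)$ exactly once. The intervals are disjoint for $0\le j\le N$. So two configurations with the same value are connected by moves.
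\end{proof}

\begin{lem}\label{lem:gap}
For $0<i<j<N$, we have
\[
\nn{G_{[0,j)}G_{[i,N)}-G_{[0,N)}}^2\le2^{1-(j-i)}.
\]
In particular, $H\in\cJ$.
\end{lem}

\begin{proof}
All three projections preserve $X(s)$. Fix its value $X=\sum_{l=0}^Nx_l2^l$, with $x_l\in\{0,1\}$. Identify this sector with $L^2$ of the probability measure proportional to $w$. The carries
\[
c_l=\Big\lfloor2^{-l}\sum_{k<l}2^ks_k\Big\rfloor\in\{0,1\}
\]
satisfy $c_0=0$, $c_N=x_N$ and $s_l=x_l+2c_{l+1}-c_l$. They form a Markov chain with weights $\prod_lT_{x_l}(c_l,c_{l+1})$, where
\[
T_0=\begin{pmatrix}1/2&1/2\\0&1\end{pmatrix},\qquad T_1=\begin{pmatrix}1&0\\1/2&1/2\end{pmatrix}.
\]
By Lemma \ref{lem:ker}, $G_{[0,j)}$ is the conditional expectation given $c_j,\dots,c_N$. Likewise $G_{[i,N)}$ is the conditional expectation given $c_0,\dots,c_i$. By the Markov property, the norm in question is $|\rho|$, where $\rho$ is the correlation coefficient of $c_i$ and $c_j$. It is zero if either variable is constant, so assume that neither is.

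The joint law of $(c_i,c_j)$ is proportional to $a_uM_{uv}b_v$. Here $M=T_{x_i}\cdots T_{x_{j-1}}$, $a$ is a positive row vector, and $b$ is column number $x_N$ of $T_{x_j}\cdots T_{x_{N-1}}$. The formula for the correlation of two binary variables gives
\[
\rho^2=(\det M)^2\,\frac{a_0a_1}{(aM)_0(aM)_1}\,\frac{b_0b_1}{(Mb)_0(Mb)_1}.
\]
We have $\det M=2^{-(j-i)}$ and
\[
(aM)_0(aM)_1\ge a_0a_1M_{00}M_{11}\ge a_0a_1\det M.
\]
Next, a vector with one zero entry is mapped by $T_0$ or $T_1$ either to a multiple of itself or to a vector whose entries have ratio $2$ or $1/2$. Stochastic matrices preserve the condition that the ratio lies in $[1/2,2]$. Since $b_0b_1\ne0$, it follows that $b_1/b_0\in[1/2,2]$. Hence
\[
(Mb)_0(Mb)_1\ge\min(b_0,b_1)^2\ge b_0b_1/2.
\]
Therefore $\rho^2\le2\det M$. This proves \eqref{eq:glue} for $H$, and so $H$ is gapped.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
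Represent $\cA_{\ge0}$ on the Hilbert space spanned by the configurations with finitely many non-zero digits. By Lemma \ref{lem:ker}, the range of $G_{\ge0}$ has the orthogonal basis $\Psi_X$, $X=0,1,2,\dots$. Let $\pi$ be the representation of $\cE$ on this range.

Splitting off the first site, and setting $\Psi_{-1}=0$, we have
\[
\Psi_{2Y}=\ket0\otimes\Psi_Y+\ket2\otimes\Psi_{Y-1},\qquad\Psi_{2Y+1}=\sqrt2\,\ket1\otimes\Psi_Y.
\]
By induction, $\nn{\Psi_X}^2=X+1$.

Let $B=\vert1\rangle\langle0\vert+\vert2\rangle\langle1\vert$ act at site $0$. It raises $X$ by one, so $S=\pi(G_{\ge0}BG_{\ge0})$ is a weighted unilateral shift. By the recursion, its weights at $X=2Y$ and $X=2Y+1$ are
\[
\sqrt{\frac{Y+1}{2Y+1}}\qquad\text{and}\qquad\sqrt{\frac{Y+1}{2Y+3}}.
\]
They are all at least $1/\sqrt3$. Thus $S(S^*S)^{-1/2}$ belongs to $\pi(\cE)$, and it is the unilateral shift, a non-unitary isometry.

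Now stack $H$ with any $H'\in\cJ$, and tensor the above representation with the GNS representation of an edge ground state of $H'$. The edge algebra of the stack is then represented on a space where it contains the unilateral shift tensored with the identity. Quotients of AF algebras are AF, and every isometry in a unital AF algebra is unitary. So this edge algebra is not AF, and Theorem \ref{thm:af} completes the proof.
\end{proof}

\appendix
\section{Notations}\label{sec:nota}

Intervals are intervals in $\bZ$. We write $\cA_\Gamma$ for the observables in $\Gamma$, and $\tau_x$ for the translation by $x$. The subscripts ``$\ge x$'' and ``$<x$'' stand for $[x,\infty)$ and $(-\infty,x)$, and $G_\emptyset=1$. An index $i$ or $j$ on $G$, $\cA$, $\Phi$, $p$, $d$, $y_t$, $\cL$, $\cE$ or $\lambda$ refers to $H_i$ or $H_j$.

States, representations and automorphisms are extended normally to the bidual. We set $\Ad v(A)=vAv^*$. The function $\chi$ is the indicator of $(1/2,\infty)$. The symbol $O(n^{-\infty})$ means $O(n^{-\kappa})$ for every $\kappa$. The constant $C$ may change from line to line. Outside Section \ref{sec:rig}, it may depend on the Hamiltonians.

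For the standard facts on nuclearity, equivalence of projections, AF algebras and $K_0$ used above, see \cite{Bl}.

\end{document}
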